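\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\def\ZZ{{\mathbb Z}}
\def\CC{{\mathbb C}}
\def\AA{{\mathbb A}}
\def\QQ{{\mathbb Q}}
\def\PP{{\mathbb P}}
\def\cH{\mathcal{H}}
\def\cL{\mathcal{L}}
\def\cO{\mathcal{O}}
\def\cS{\mathcal{S}}
\def\cT{\mathcal{T}}
\def\cX{\mathcal{X}}
\def\cY{\mathcal{Y}}
\newcommand{\ol}{\overline}
\newcommand{\git}{/\!/}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Res}{Res}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{notation}[lemma]{Notation}
\numberwithin{equation}{section}

\begin{document}

\title[Gromov-Witten invariants from half of the fixed locus]{Gromov-Witten invariants from half of the fixed locus of a $\CC^*$ action}
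\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the equivariant Gromov-Witten invariants of a smooth projective variety with a $\CC^*$ action are determined, in all genera, by classical cohomological data and the invariants of those fixed components whose normal weights have non-negative sum. The same input determines the invariants of the other fixed components and of all the stacky GIT quotients. As a condition on the sum of the weights, this is optimal.
\end{abstract}

\maketitle

\section{Introduction}

A torus which acts on a smooth projective variety $X$ also acts on the moduli spaces of stable maps to $X$. The virtual localization formula of T.~Graber and R.~Pandharipande \cite{GP} then turns each equivariant Gromov-Witten invariant into a sum over graphs. An arbitrary action of $T=\CC^*$ was treated by Anca and Andrei Musta\c{t}\u{a} in \cite{MM}. They described the contribution of the families of chains of orbits through the Bialynicki-Birula decomposition and the variation of GIT. This reduces the invariants of $X$ to the descendant invariants of \emph{all} the components of the fixed locus $X^T$.

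The invariants of the components are the difficult input in this reduction. We show that much of that input is redundant. For a component $F$ of $X^T$, let $N_w$ be the part of $TX|_F$ of weight $w$, and put
\[ \sigma_m(F)=\sum_{m\mid w} w\,\rk N_w, \qquad \sigma(F)=\sigma_1(F). \]
We call $F$ \emph{essential} if $\sigma_m(F)\geq 0$ for all $m\geq 1$. Thus the normal weights of an essential component have non-negative sum. Our main result, Theorem \ref{main}, says that \emph{the equivariant descendant invariants of $X$ are determined in all genera by the invariants of the essential components and the following classical data:}
\begin{itemize}
\item the cohomology ring of $X^T$ with its integration map, and the Chern characters of the bundles $N_w$;
\item the image in $H^*_T(X^T)$ of the equivariant cohomology of $X$, and of the fixed loci of the finite subgroups of $T$;
\item the equivariant class of a polarization.
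\end{itemize}
The invariants of the remaining components, and the orbifold invariants of every stacky GIT quotient of $X$, are determined as well. There is no hypothesis on the weights, on the orbits, or on the quantum cohomology of the components.

The sign condition cannot be improved (Theorem \ref{sharp}). Given a set $A\subset\ZZ$, the components with $\sigma(F)\in A$ suffice for every $X$ if and only if $A$ contains all non-negative integers or all non-positive integers. Among actions with normal weights $\pm1$, every type of essential component is needed in some example. For other weights the conditions with $m>1$ discard further components, and we do not decide whether every type that remains is needed.

As an illustration, let $Z\subset Y$ be smooth of codimension $r\geq2$, and let $X$ be the blow-up of $Y\times\PP^1$ along $Z\times\{0\}$. The fixed components are $\mathrm{Bl}_ZY$, $Z$ and $Y$, with $\sigma=1$, $1-r$ and $-1$. Given the classical data, the invariants of $\mathrm{Bl}_ZY$ therefore determine those of both $Y$ and $Z$. For the inverse action we get the opposite implication, which is due to H.~Fan \cite{Fan}.

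The closest earlier results are of two kinds. Fan \cite{Fan} determined the invariants of a projective bundle in all genera from the absence of poles in the equivariant invariants of a master space, starting from the fibre classes; see also \cite{FL}. We follow this outline. His induction uses a line bundle which is positive enough on the relevant curves, and a general wall does not provide one. In genus zero, H.~Iritani \cite{Ir2} decomposed the quantum $D$-module of a blow-up, and Z.~Gu, S.~Yu and T.~Y.~Yu \cite{GYY} extended this to simple GIT wall-crossings, where the weights are $\pm1$. There the module of one quotient splits into that of the other and $|\sigma(F)|$ copies of that of the wall $F$. So the role of the sign of $\sigma$ is already visible in those cases. Our argument applies to all genera and all weights, and does not use these decompositions.

We cross the critical values of the moment map one at a time, cutting $X$ just below and just above each of them. The cut is an orbifold whose equivariant invariants are polynomials in the equivariant parameter $\lambda$. We exploit this through the shift operator of \cite{Se, BMO, Ir1}. Its $k$-th power preserves polynomial insertions, while it scales the contribution of $F$ roughly by $\lambda^{k\sigma(F)}$. A change in the invariants of components with $\sigma<0$ alone would therefore create a pole. A fractional version of the same construction determines the contribution of the chains of orbits. It extends the recursion of A.~Givental and J.~Brown \cite{Giv, Br}, in the spirit of the pole subtraction of M.~Aganagic and A.~Okounkov \cite{AO}.

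Section 2 introduces the cuts and the form of the localization formula that we use. Section 3 deals with the shift operator and the chains of orbits. In section 4 we cross a wall, prove the main theorem, and construct the examples.

\section{The fixed locus and the cuts of $X$}

Cohomology has rational coefficients, and $H^*_T(\mathrm{pt})=\QQ[\lambda]$. Odd classes are allowed, and we omit the Koszul signs. The smooth complex projective variety $X$ may be disconnected, and the action may have a kernel.

Let $\omega\in H^2_T(X)$ be the class of a linearized ample $\QQ$-line bundle. At a fixed point $x$ we write $\omega|_x=-\mu(x)\lambda$. For $x\in X$, let $x_0$ and $x_\infty$ be the limits of $t\cdot x$ as $t\to0$ and $t\to\infty$. Then $\mu(x_0)<\mu(x_\infty)$ unless $x$ is fixed. For a root of unity $\eta\in T$, the fixed locus $X^\eta$ is smooth and projective, and $H^*_T(X^\eta)$ injects into $H^*(X^T)[\lambda]$.

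\begin{definition}
The \emph{classical data} of $(X,\omega)$ are the graded algebra $H^*(X^T)$ with its integration map, the classes $\ch(N_w)$ for $w\in\ZZ$, the subalgebras $H^*_T(X^\eta)\subset H^*(X^T)[\lambda]$ for all roots of unity $\eta$, and the element $\omega$. An \emph{isomorphism of classical data} is an isomorphism of graded algebras $\theta:H^*(X^T)\to H^*(X'^T)$ which preserves all of these.
\end{definition}

We fix such an isomorphism between $(X,\omega)$ and $(X',\omega')$. It matches the fixed components and preserves $\mu$ and $\sigma_m$. We say that a quantity attached to $X$ \emph{agrees} if $\theta$ carries it to the corresponding quantity for $X'$. A variety or stack agrees if all its Gromov-Witten invariants do.

By these we mean the descendant invariants of all genera, indexed by rational homology classes of curves. For $X$ itself they are equivariant. For a stack $Y$ we use \cite{AGV}, with insertions from the cohomology of the inertia stack $IY$ and $\psi$-classes from the coarse curve. Invariants without marked points follow from the others by the divisor and dilaton equations, so we disregard them.

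\subsection{Stacky quotients and cuts}

For $a\in\QQ\setminus\mu(X^T)$, the stable locus of $\omega+a\lambda$ and its quotient are
\[ X^s_a=\{x\in X;\ \mu(x_0)<a<\mu(x_\infty)\}, \qquad Y_a=[X^s_a/T]. \]
We have $IY_a=\bigsqcup_\eta Y_a^\eta$, where $Y_a^\eta=[(X^\eta)^s_a/T]$.

For two such numbers $a<b$, let $T$ act on $X\times\PP^1$ by $t(x,y)=(tx,t^{-1}y)$. The polarization $\omega-a[0]+b[\infty]$ has no strictly semistable points. Its stable locus is
\[ U=(X^s_a\times\{0\})\cup(\{x;\ \mu(x_0)<b,\ \mu(x_\infty)>a\}\times\CC^*)\cup(X^s_b\times\{\infty\}). \]
The \emph{cut} $W=X_{[a,b]}=[U/T]$ is a smooth Deligne-Mumford stack with projective coarse space; see \cite{EG}, and compare the targets $X_{(j,j')}$ of \cite{MM}. Scaling $y$ gives an action of $T$ on $W$.

The map $(x,y)\mapsto y\cdot x$ identifies the complement of the divisors $Y_a$ and $Y_b$ with an open subset of $X$. Hence $W^T$ consists of $Y_a$, $Y_b$ and the components $F\subset X^T$ with $a<\mu(F)<b$. Let $\kappa:H^*_T(X)\to H^*_T(W)$ be induced by $U\to X$, and let $\xi=\kappa(\lambda)$. The normal bundles of $Y_a$ and $Y_b$ have Euler classes $\lambda-\xi$ and $\xi-\lambda$. Accordingly we put
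\[ \mu=a,\ \sigma=1\ \mbox{ on } Y_a, \qquad \mu=b,\ \sigma=-1\ \mbox{ on } Y_b. \]
The class $\omega_W=\kappa(\omega)-a[Y_a]+b[Y_b]$ is ample and has weight $-\mu$ at each fixed point.

\begin{notation}\label{cases}
We use the cut in two cases, each with a class $h\in H^2_T(W)$.
\begin{itemize}
\item[(I)] $\mu(X^T)\subset(a,b)$. Then $W=X$, and we put $h=0$.
\item[(II)] $\mu(X^T)\cap(a,b)=\{c\}$. Let $X^{ss}$ be the semistable locus of $\omega+c\lambda$, and put $h=\kappa(\omega+c\lambda)$. This is the pull-back of an ample class under the invariant map $W\to X^{ss}\git T$.
\end{itemize}
In both cases $h$ is nef and has weight zero at each fixed point. We call $\omega_W\cdot\beta$ the \emph{degree} of a curve class $\beta$, and $h\cdot\beta$ its \emph{height}. Closures of orbits have height zero. Degrees, heights and the values of $\mu$ have bounded denominators, and $[[q]]$ will denote power series in a suitable root of $q$.
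\end{notation}

For a root of unity $\zeta$, the stack of pairs formed by a point $p\in W$ and an isomorphism $\zeta p\cong p$ is
\[ W^\zeta=(X^\zeta)_{[a,b]}\sqcup\bigsqcup_{\eta\neq\zeta}(Y_a^\eta\sqcup Y_b^\eta). \]
In particular $W^1=IW$. The fixed locus of each $W^\zeta$ is $I(W^T)$. For a component $F$ of $W^T$ put
\[ \cH_F=H^*(IF)[\lambda^{\pm1}], \qquad \cH=\bigoplus_F\cH_F, \qquad \cH^+=H^*_T(IW)\subset\cH. \]
A subscript $F$ denotes the component in $\cH_F$. The orbifold pairing is
\[ (\alpha,\gamma)=\sum_F\int_{IF}\frac{\alpha_F\,\inv^*\gamma_F}{e^T(N_{IF|IW})}, \]
where $\inv$ is the involution $\eta\mapsto\eta^{-1}$. The $\QQ[\lambda]$-module $\cH^+$ is free, the pairing is perfect on it, and $\cH^+[\lambda^{-1}]=\cH$. We fix dual bases $\phi_i$, $\phi^i$ of $\cH^+$.

\begin{lemma}\label{classical}
a) The map $\theta$ induces ring isomorphisms $H^*(Y_a^\eta)\cong H^*(Y_a'^{\,\eta})$ which are compatible with the Kirwan maps and with integration. The resulting isomorphism $\cH\cong\cH'$ preserves the pairing and all the subspaces $H^*_T(W^\zeta)$.

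b) Let $\nu\in\QQ\setminus\{0\}$, let $F$ be a component of $W^T$, and let $\gamma_0\in H^*(IF)$. There is a class $\gamma\in H^*_T(W^\zeta)$ with the following properties:
\begin{itemize}
\item $\gamma_F$ is $\gamma_0$ times the Euler class of the part of $N_{IF|W^\zeta}$ whose weights $w$ satisfy $\nu w>0$;
\item $\gamma_{F_1}=0$ for all components $F_1\neq F$ with $\nu\mu(F_1)\geq\nu\mu(F)$.
\end{itemize}
\end{lemma}

\begin{proof}
a) The Kirwan map $H^*_T(X^\eta)\to H^*(Y_a^\eta)$ is surjective \cite{Ki}. By \cite{Ka}, the image of $\gamma$ has integral
\[ \Res_{\lambda=0}\sum_{F\subset X^T,\ \mu(F)<a}\int_F\frac{\gamma|_F}{e^T(N_{F|X^\eta})}. \]
This depends only on the classical data, and by Poincar\'e duality it determines the kernel. Kirwan surjectivity for $X^\zeta\times\PP^1$ shows that $H^*_T((X^\zeta)_{[a,b]})$ is generated as an algebra by $\lambda$, $[Y^\zeta_a]$ and $\kappa(H^*_T(X^\zeta))$. The restrictions of these generators to the fixed locus agree.

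b) By symmetry assume $\nu<0$. If $F\subset Y_b$, push $\gamma_0$ forward. If $F\subset Y_a$, the Euler class is $1$, and we use the surjectivity of $H^*_T(W^\zeta)\to H^*_T(IY_a)$.

If $F\subset X^T$, consider the cell $\{x\in X^\zeta;\ x_0\in F\}$. Choose an equivariant resolution of its closure, which is an isomorphism over the cell and to which the projection to $F$ extends. Pull $\gamma_0$ back to the resolution, push it forward to $X^\zeta$, and apply $\kappa$. Every point $x$ in the boundary of the cell has $\mu(x_0)>\mu(F)$, so this class has both properties.
\end{proof}

\subsection{Gromov-Witten invariants}

We recall the shape of the virtual localization formula for $W$. See \cite{GP, CKL} for the theorem, \cite[section 2]{MM} for families of orbits, and \cite{Liu} for twisted curves.

A finite cover of $T$ acts on the domain of a fixed stable map. Cut the domain at all nodes whose smoothing parameter has nonzero weight. Such nodes cannot be smoothed within the fixed locus. The resulting pieces are stable maps of two kinds.
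\begin{itemize}
\item A \emph{vertex} carries the trivial action and is mapped to a component $F$ of $W^T$. Its $\psi$-classes are nilpotent.
\item A \emph{chain} is a chain of rational curves which cover orbits, along which $\mu$ is monotone. It has genus zero, height zero and positive degree, and it has special points only at its two ends. The $\psi$-class at an end is a nonzero rational multiple of $\lambda$ plus a nilpotent class.
\end{itemize}

The \emph{vertex terms} of $F$ are its invariants twisted by $1/e^T(R\pi_*\ev^*N_{F|W})$, where $\pi$ is the universal curve. The \emph{chain terms} are the contributions of single chains to the one-point and two-point descendant invariants of $W$. Both kinds of terms are summed over all classes of given degree and height.

By the splitting axiom, each invariant of $W$ is a sum over connected graphs of products of such terms, divided by the number of automorphisms of the graph. Each cut node contributes the insertion
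\[ \sum_i\frac{\phi_i\otimes\phi^i}{-\psi-\psi'}. \]
Two vertices are never adjacent, and two chains may be adjacent only if their weights at the node do not cancel. The last rule requires the chain terms to be separated according to the weights at their ends. This needs no further information: insert $\phi_i/(-z-\psi)$ at an end and take partial fractions in $z$.

\begin{lemma}\label{vertex}
A component $F$ of $W^T$ agrees if and only if its vertex terms agree.
\end{lemma}

\begin{proof}
By the quantum Riemann-Roch theorem \cite{CG, Ts}, twisted invariants are universal expressions in the untwisted ones, the pairing, and the Chern characters and ages of the twisting bundles on $IF$. This gives one implication.

For the other, note that twisted invariants satisfy the divisor equation. Iterating it, we express $\sum_\beta P(\beta)\langle\cdots\rangle_\beta$ through vertex terms, for any polynomial $P$ on $H_2(F)$. The sum runs over finitely many classes, so it determines the term of each $\beta$. Finally, $1/e^T(R\pi_*\ev^*N_{F|W})$ is a known nonzero monomial in $\lambda$ times $1+O(\lambda^{-1})$. The untwisted invariant is therefore a coefficient of the twisted one.
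\end{proof}

\section{The shift operator and the chains of orbits}

In this section all curves have genus zero and height zero. For $\alpha\in\cH[z]$ put
\[ L\alpha=\alpha(z)+\sum_{\beta\neq0}\sum_i q^{\omega_W\cdot\beta}\Big\langle\alpha(\psi),\frac{\phi_i}{-z-\psi}\Big\rangle^W_{0,2,\beta}\phi^i. \]
Let $S(z)$ be the restriction of $L$ to $\cH$, extended linearly in $z$, and let $S^*(z)$ be its adjoint. By localization, each coefficient of $q$ in $S(z)$ is a rational function of $z$ with poles only at rational multiples of $\lambda$. We also regard such functions as Laurent series at $z=0$.

The WDVV and string equations give the standard identity (see \cite{Giv})
\begin{equation}\label{wdvv}
L\Big(\frac{\alpha}{x+z}\Big)=\frac{S(z)S^*(x)\alpha}{x+z}, \qquad \alpha\in\cH.
\end{equation}
In particular $S^*(-z)=S(z)^{-1}$. Expanding (\ref{wdvv}) in $1/x$, we see that $S(z)^{-1}L$ preserves $\cH^+[z][[q]]$. It is the identity at $q=0$, so it is invertible. Hence
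\begin{equation}\label{tangent}
\cT:=L\big(\cH^+[z][[q]]\big)=S(z)\,\cH^+[z][[q]]\ \subset\ \cH((z))[[q]].
\end{equation}

\begin{notation}
On each component of $IF$, split $N_{F|W}$ formally into lines with Chern root $\rho$, weight $w$ and age $f\in[0,1)$. For $\nu\in\QQ\setminus\{0\}$ define
\[ e_{\nu,F}=\prod_{(\rho,w,f)}\frac{\prod_{0\leq j\leq\nu w}(\rho+w\lambda+jz)}{\prod_{\nu w<j<0}(\rho+w\lambda+jz)}, \qquad
\Delta_F=\prod_{(\rho,w,f)}\frac{\prod_{0\leq j<w}(\rho+w\lambda+jz)}{\prod_{w\leq j<0}(\rho+w\lambda+jz)}, \]
where $j$ runs over $f+\ZZ$. The \emph{shift operator} $\cS$ on $\cH((z))[[q]]$ is given by
\[ (\cS v)_F=q^{\mu(F)-a}D_Fv_F, \qquad (D_Fv_F)(\lambda,z)=\Delta_F\cdot v_F(\lambda+z,z). \]
\end{notation}

The expansion of $\Delta_F$ at $z=0$ is a power series whose constant term is invertible in $\cH_F$. All its coefficients have degree at most $\sigma(F)$ in $\lambda$.

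For varieties, part (b) below is the intertwining property of shift operators from \cite{BMO, Ir1}.

\begin{proposition}\label{seidel}
a) Let $\nu\in\QQ\setminus\{0\}$ and $\zeta=e^{2\pi i\nu}$. For $\alpha\in\cH^+$ and $\gamma\in H^*_T(W^\zeta)$, no coefficient of $q$ in
\begin{equation}\label{relation}
\sum_Fq^{-\nu\mu(F)}\int_{IF}\frac{(S(z)\alpha)_F\cdot(\inv^*\gamma_F)|_{\lambda\mapsto\lambda+\nu z}}{e_{\nu,F}}
\end{equation}
has a pole along $\lambda+\nu z=0$.

b) $\cS\cT\subset\cT$.
\end{proposition}

\begin{proof}
Write $\nu=l/m$ in lowest terms, with $m>0$. Let $E$ be the quotient stack of $W\times(\CC^2\setminus\{0\})$ by the action $s(p,y_1,y_2)=(s^lp,s^my_1,sy_2)$ of $\CC^*$. It is a bundle with fibre $W$ over $B=\PP(m,1)$. The point $0=\{y_1=0\}$ of $B$ is ordinary, and $\infty=\{y_2=0\}$ has stabilizer $\ZZ_m$.

Let $T$ act on $E$ through $W$, and call its parameter $\lambda_\infty$. Let a second torus $T_1$ scale $y_2$, and call its parameter $z/m$. Then the tangent line to $B$ at $0$ has weight $-z$. The torus $T\times T_1$ acts on the fibre over $0$ through the character $\lambda=\lambda_\infty-\nu z$, while $T_1$ acts trivially on the fibre over $\infty$. In the inertia stack of that fibre, the part over $e^{2\pi i/m}$ is $[W^\zeta/\ZZ_m]$. Since $\ZZ_m$ acts through a connected group, this part has the same cohomology as $W^\zeta$.

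The equivariant classes $\omega_W$ and $h$ define classes on $E$. Let $M$ be the proper stack of two-pointed stable maps to $E$ of genus zero, height zero and given degree, which have degree one over $B$. In a map fixed by $T_1$, one component $C_0$ dominates $B$. The other components and the marked points lie over $0$ and $\infty$.

a) Let $M^\circ\subset M^{T_1}$ be the locus where the first marked point lies over $0$ and the second is the point of $C_0$ over $\infty$. It is open and closed in $M^{T_1}$, because a node of $C_0$ over $\infty$ has nonzero $T_1$-weight. Consider the equivariant integral
\[ \int_{[M^\circ]^{vir}}\frac{\ev_1^*\alpha\ \ev_2^*\gamma}{e^{T\times T_1}(N^{vir}_{M^\circ})}. \]
The stack $M^\circ$ is proper and $T_1$ acts on $N^{vir}_{M^\circ}$ with nonzero weights. So the integral lies in $\QQ[\lambda_\infty]((z^{-1}))$, and it is a finite sum of homogeneous terms. Localization with respect to $T$ will express it as the expansion in $\lambda_\infty/z$ of a rational function. That function then has no pole along $\lambda_\infty=0$.

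At a $T$-fixed point of $M^\circ$, the curve $C_0$ lies in $F\times B$ for some component $F$ of $W^T$. Its projection to $F$ has degree zero, and its two monodromies in $F$ are inverse to each other. Such curves are parametrized by $IF$, and the fixed part of their obstruction space vanishes. They have height zero and degree $-\nu\mu(F)$.

A line $(\rho,w,f)$ in $N_{F|W}$ gives a line bundle on $C_0$ of degree $\nu w$ and of age $f$ at $0$. Its monomial sections over the open orbit have order $j\in f+\ZZ$ at $0$, order $\nu w-j$ at $\infty$, and equivariant Chern class $\rho+w\lambda+jz$. Those with both orders non-negative form a basis of $H^0$, and those with both orders negative form a basis of $H^1$. Thus $N_{F|W}$ contributes $1/e_{\nu,F}$. The directions along $B$ contribute the inverse Euler class of its tangent line at $0$, and also at $\infty$ if $m=1$. Up to sign this is a power of $z$, and it is the same for all terms.

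Over $0$, either the first marked point lies on $C_0$, or an arbitrary fixed two-pointed stable map to $W$ is attached, with smoothing factor $1/(-z-\psi)$. The sum over these possibilities replaces $\alpha$ by $S(z)\alpha$. We obtain (\ref{relation}) up to the common power of $z$, which proves (a).

b) Take $\nu=-1$, so that $B=\PP^1$. Push $\alpha,\gamma\in\cH^+$ forward from the fibres over $0$ and $\infty$, and integrate their pull-backs over the whole of $M$. The result is a polynomial in $\lambda_\infty$ and $z$.

Now localize with respect to $T\times T_1$. The computation is the one above, with two changes. The push-forwards cancel the power of $z$. Curves may also be attached over $\infty$, which replaces $\gamma$ by $S(-z)\gamma$, with parameter $\lambda_\infty$. Substitute $\lambda=\lambda_\infty+z$, and then rename $\lambda_\infty$ as $\lambda$. This turns $e_{-1,F}$ into $e^T(N_{IF|IW})/\Delta_F$. Summing over all degrees, we get
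\[ \big(\cS S(z)\alpha,\ S(-z)\gamma\big)\in\QQ[\lambda,z][[q]]. \]
The pairing is perfect on $\cH^+$, so $S(z)^{-1}\cS S(z)\alpha\in\cH^+[z][[q]]$. Since $\cS$ commutes with $z$ and $q$, (b) follows from (\ref{tangent}).
\end{proof}

\begin{proposition}\label{chains}
If the vertex terms of genus zero and height zero agree in all degrees $<d$, then the chain terms agree in all degrees $\leq d$.
\end{proposition}

\begin{proof}
By induction we may assume that the chain terms, and hence $S$, agree in degrees $<d$. Let $\delta S$ be the difference between the coefficients of $q^d$ in $S$ for $W$ and for $W'$. We first show that its only pole is $z=0$.

Fix $\nu$, $F$ and $\gamma_0\in H^*(IF)$, and take $\gamma$ from Lemma \ref{classical}(b) with $\zeta=e^{2\pi i\nu}$. By Lemma \ref{classical}(a) we may use $\gamma$ in (\ref{relation}) for both $W$ and $W'$. Subtract the two coefficients of $q^{d-\nu\mu(F)}$. A component $F_1\neq F$ with $\gamma_{F_1}\neq0$ has $\nu\mu(F_1)<\nu\mu(F)$. It contributes through a coefficient of $S$ of degree $<d$, so it drops out.

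A line $(\rho,w,f)$ satisfies $\nu w\in f+\ZZ$ exactly when the stabilizer at $\infty$ acts trivially on it, that is, when it is tangent to $W^\zeta$ there. So the Euler class in $\gamma_F$ cancels precisely the factors of $e_{\nu,F}$ with $j=\nu w$. It follows that
\[ \int_{IF}(\delta S(z)\alpha)_F\cdot\inv^*\gamma_0\cdot\varepsilon \]
is regular along $\lambda+\nu z=0$, where the class $\varepsilon$ is regular and invertible there and does not depend on $\gamma_0$. By Poincar\'e duality, $\delta S$ has no pole at $z=-\lambda/\nu$.

A chain term with $\phi_i/(-z-\psi)$ inserted at one end is regular at $z=0$ and vanishes at $z=\infty$. It is thus determined by its polar parts at the points $z=-\lambda/\nu$. A vertex term with this insertion has a pole only at $z=0$.

The string equation expresses the one-point series through $S(z)1$. Hence the difference of the one-point series in degree $d$ has no pole at any $z=-\lambda/\nu$. Only a single vertex or a single chain can contribute to this difference, since in all other graphs every piece has degree $<d$. So the one-point chain terms of degree $d$ agree.

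By (\ref{wdvv}), the difference of the two-point series in degree $d$ is, up to sign, $(\delta S(z)+\delta S^*(x))/(x+z)$. This has no pole at $z=-\lambda/\nu$ either. As the one-point chains now agree, again only a single vertex or a single chain contributes. So the two-point chain terms of degree $d$ agree.
\end{proof}

\begin{corollary}\label{all}
The variety $X$ agrees if and only if all the components of $X^T$ agree.
\end{corollary}

\begin{proof}
We work in case (I). If all the components agree, then so do all vertex and chain terms, by Lemma \ref{vertex} and Proposition \ref{chains}. Hence the invariants of $X$ agree in each degree. The divisor equation separates the curve classes, as in Lemma \ref{vertex}.

Otherwise, let $d$ be the least degree in which some vertex term does not agree. The chain terms agree in degrees $\leq d$. In a graph of degree $d$ which contains a chain, all vertices have degree $<d$. So the invariants of $X$ and $X'$ in degree $d$ differ exactly by the difference of the vertex terms, which is not zero.
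\end{proof}

\section{Computations across a wall}

We now work in case (II) of Notation \ref{cases}. Let $G$ be the union of the components of $X^T$ on which $\mu=c$. The \emph{type} of a vertex term or of a graph is the pair formed by its genus and its height.

\begin{lemma}\label{base}
The vertex terms of type $(0,0)$ of $G$ and of $Y_b$ agree.
\end{lemma}

\begin{proof}
The class $h$ is ample on $G$, so only constant maps to $G$ occur. Their terms are products of integrals over $\ol{M}_{0,n}$ and integrals $\int_G\alpha_1\cdots\alpha_n/e^T(N_{G|X})$. These agree.

For $Y_b$, fix the sectors $\eta_1,\dots,\eta_n$ of the marked points, and lift the insertions to classes $\alpha_i\in H^*_T(X^{\eta_i})$.

Suppose first that the degree is zero. Let $\ZZ_m=\langle\eta\rangle$ be the group generated by the $\eta_i$. In genus zero this is the whole monodromy group of the map. Twisting a point of $Y_b^\eta$ by a $\ZZ_m$-torsor defines a morphism
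\[ \ol{M}_{0,(\eta_i)}(B\ZZ_m)\times Y_b^\eta\longrightarrow\ol{M}_{0,(\eta_i)}(Y_b,0), \]
which is proper and \'etale of degree $1/m$. Let $\cL$ be the line bundle of the universal torsor, and let $V_j$ be the eigenbundles of $\ZZ_m$ in $TX|_{X^\eta}$. The obstruction bundle pulls back to $\bigoplus_jR^1\pi_*\cL^{\otimes j}\boxtimes V_j$, and the twisting complex to $R\pi_*\cL\boxtimes N_{Y_b|W}$. So the vertex term is the integral over $Y_b^\eta$ of $\alpha_1\cdots\alpha_n$ times a universal polynomial in $\lambda^{\pm1}$, $\xi$ and the classes $\ch(V_j)$. The restriction of $V_j$ to $X^T$ is $\bigoplus_{w\equiv j}N_w$, so its equivariant Chern character agrees. We conclude by Lemma \ref{classical}(a).

Suppose now that the degree is positive. Let $\cX\to\AA^1$ be the deformation of $X^{ss}$ to the normal bundle of $G$. It is affine over $X^{ss}\times\AA^1$, so it has a good quotient, and its fixed locus is $G\times\AA^1$. Let $\cY$ be the quotient stack of the open set of points of $\cX$ which have no limit as $t\to\infty$. Then $\cY$ is smooth over $\AA^1$, with general fibre $Y_b$. The map $\cY\to\cX\git T$ is proper, and it has fibres of positive dimension only over $G\times\AA^1$. Curves of height zero are contracted by this map. The stack of stable maps of height zero and given positive degree to the fibres of $\cY$ is therefore proper over $\AA^1$. The classes $\alpha_i$ and the twisting bundle extend to the family through $\cX\to X$. By deformation invariance we may compute on the central fibre.

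The central fibre is a bundle over $G$. Its fibre is $[(V\setminus V^-)/T]$, where $V=\bigoplus_wV^{(w)}$ is the normal representation and $V^-$ is its negative part. The structure group is $\prod_wGL(V^{(w)})$. Each $\alpha_i$ becomes its restriction to $G$, which is a polynomial in $\xi$ with coefficients in $H^*(G)$. The moduli stack is the associated bundle whose fibre is the proper stack of stable maps to $[(V\setminus V^-)/T]$. In genus zero its virtual class is the fibrewise one. Integrating along the fibres, we get an integral over $G$ of the coefficients of the $\alpha_i|_G$ times universal polynomials in $\lambda^{\pm1}$ and the Chern classes of the $N_w$. This agrees.
\end{proof}

For $t\in\cH[z]$ consider the formal series
\[ J(t)=t(z)+\sum_{n,\ h\cdot\beta=0}\ \sum_i\frac{q^{\omega_W\cdot\beta}}{n!}\Big\langle t(\psi),\dots,t(\psi),\frac{\phi_i}{-z-\psi}\Big\rangle^W_{0,n+1,\beta}\phi^i, \]
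where unstable terms are omitted. Put $u(t)=[J(t)]_+$, where $[\ ]_+$ keeps the non-negative powers in the Laurent expansion at $z=0$.

Graphs whose last marked point lies on a vertex give only negative powers of $z$. Those where it lies on a chain are regular at $z=0$. Thus $u(t)$ is $t$ plus the sum over all trees of type $(0,0)$ rooted at the end of a chain. In other words, $u_F(t)$, evaluated at $z=\psi$, is the total insertion at a special point of a vertex on $F$ when the rest of the graph has type $(0,0)$. The series $u(0)$ contains only positive powers of $q$, and the derivative of $u$ at $0$ is $\alpha\mapsto[L\alpha]_+$.

The next lemma is where the sign of $\sigma$ enters.

\begin{lemma}\label{rigid}
For each component $F$ of $W^T$ with $\sigma(F)<0$, let
\[ \Phi_F(u)=\sum_{n\geq1,\ d\geq0}\frac{q^d}{n!}\,\Phi_{F,n,d}(u,\dots,u). \]
Here each $\Phi_{F,n,d}$ is a symmetric $\QQ[\lambda^{\pm1}]$-multilinear form on $\cH_F[[z]]$ which depends on finitely many Taylor coefficients of its arguments. Put $\Psi(t)=\sum_F\Phi_F(u_F(t))$. Suppose that all derivatives of $\Psi$ of positive order at $t=0$, in directions from $\cH^+[z]$, lie in $\QQ[\lambda][[q]]$. Then all $\Phi_F$ are zero.
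\end{lemma}

\begin{proof}
Suppose not. If $\Phi_{F,n,d}\neq0$ and $d$ is least possible, then $\Phi_{F,n,d}$ is the coefficient of $q^d$ in the $n$-th derivative of $\Phi_F$ at $u_F(0)$. So there is a least $n\geq1$ for which the $n$-th derivatives $B_F$ of $\Phi_F$ at $u_F(0)$ are not all zero.

By the chain rule and the minimality of $n$, the $n$-th derivative of $\Psi$ at $0$ is
\[ (\alpha_1,\dots,\alpha_n)\longmapsto\sum_FB_F\big([L\alpha_1]_{+,F},\dots,[L\alpha_n]_{+,F}\big). \]
Hence $\sum_FB_F([v_1]_{+,F},\dots,[v_n]_{+,F})\in\QQ[\lambda][[q]]$ for all $v_i\in\cT$. By Proposition \ref{seidel}(b) we may take $v_1=\cS^kL\alpha_1$. This gives
\begin{equation}\label{shifted}
\sum_Fq^{k(\mu(F)-a)}B_F\big([D_F^k(L\alpha_1)_F]_+,[L\alpha_2]_{+,F},\dots,[L\alpha_n]_{+,F}\big)\in\QQ[\lambda][[q]]
\end{equation}
for all $k\geq0$ and all $\alpha_i\in\cH^+[z]$.

Let $\mu_*$ be the least value of $\mu(F)$ with $B_F\neq0$. Let $d_*$ be the least exponent of $q$ which occurs in the $B_F$ with $\mu(F)=\mu_*$. For these $F$, let $b_F$ be the coefficient of $q^{d_*}$ in $B_F$. The forms $b_F$ are not all zero. Take $k$ so large that $k(\mu(F)-\mu_*)>d_*$ whenever $\mu(F)>\mu_*$. The coefficient of $q^{k(\mu_*-a)+d_*}$ in (\ref{shifted}) is then
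\begin{equation}\label{leading}
\sum_{\mu(F)=\mu_*}b_F\big(D_F^k\alpha_{1,F},\alpha_{2,F},\dots,\alpha_{n,F}\big)\in\QQ[\lambda].
\end{equation}

Choose $R$ such that the $b_F$ depend only on their arguments modulo $z^R$. Let $\alpha_1,\dots,\alpha_n$ run through the finite set of elements $z^j\phi_i$ with $j<R$. Since $\sigma(F)\leq-1$, each application of $D_F$ lowers the degree in $\lambda$ by at least one. So (\ref{leading}) has degree at most $C-k$ in $\lambda$, with $C$ independent of $k$. Being a polynomial, it vanishes for $k>C$.

The elements $z^j\phi_i$ form a basis of $\cH[z]/(z^R)$ over $\QQ[\lambda^{\pm1}]$. So do their images under $\bigoplus_FD_F^k$, because this operator commutes with $z$ and is multiplication by an invertible class modulo $z$. The multilinear form $\sum b_F$ therefore vanishes identically. Its terms live on different summands of $\cH$, so each $b_F$ is zero. This is a contradiction.
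\end{proof}

\begin{proposition}\label{wall}
If $Y_a$ and the components of $G$ with $\sigma\geq0$ agree, then $Y_b$ and all the components of $G$ agree.
\end{proposition}

\begin{proof}
By Lemmas \ref{vertex} and \ref{base}, all vertex terms of type $(0,0)$ agree. By Proposition \ref{chains}, so do all chain terms, and hence so does $u(t)$.

Suppose that some vertex term does not agree, and choose its type $(g,s)$ minimal for the product order. Then $(g,s)\neq(0,0)$. Let $\Phi_F$ be the difference between the generating series of the vertex terms of type $(g,s)$ for $F$ and for its counterpart in $W'$. By hypothesis and Lemma \ref{vertex}, $\Phi_F=0$ unless $\sigma(F)<0$.

Compare the graph sums of type $(g,s)$ for $W$ and $W'$. Every vertex has genus at most $g$ and height at most $s$. By minimality, a graph contributes equally to both sums unless it has a vertex of type exactly $(g,s)$. In that case the graph is a tree and all its other pieces have type $(0,0)$. In particular this vertex is unique. Summing over the trees attached to it, we find that the descendant potentials of $W$ and $W'$ of type $(g,s)$ differ by
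\[ \sum_F\Phi_F(u_F(t)), \]
up to a term independent of $t$.

Both $W$ and $W'$ are proper, so their invariants with insertions in $\cH^+[\psi]$ are polynomials in $\lambda$. Lemma \ref{rigid} gives $\Phi_F=0$ for all $F$, which is a contradiction. So all vertex terms agree, and Lemma \ref{vertex} completes the proof.
\end{proof}

\begin{theorem}\label{main}
Let $(X,\omega)$ and $(X',\omega')$ be polarized smooth projective varieties with $\CC^*$ actions, and let $\theta$ be an isomorphism of their classical data. Suppose that $\theta$ preserves the Gromov-Witten invariants of every essential component of $X^T$. Then, in all genera and with arbitrary descendant insertions, $\theta$ preserves
\begin{itemize}
\item[a)] the Gromov-Witten invariants of every component of $X^T$;
\item[b)] the equivariant Gromov-Witten invariants of $X$, and hence also the ordinary ones;
\item[c)] the orbifold Gromov-Witten invariants of every quotient $Y_a$.
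\end{itemize}
\end{theorem}

\begin{proof}
We first claim that a component $F$ with $\sigma(F)<0$ agrees as soon as all components with smaller $\mu$ agree.

Replace $\omega$ by $\omega-\epsilon c_1^T(TX)$, and similarly for $\omega'$, where $\epsilon>0$ is small and rational. The new classes are ample and correspond under $\theta$. The function $\mu$ becomes $\mu+\epsilon\sigma$. A component which is now not above $F$ either had smaller $\mu$ than $F$, and so agrees, or has $\sigma\leq\sigma(F)<0$. Start from a value $a$ below all critical values, where $Y_a$ is empty. Proposition \ref{wall} then applies successively to each critical value up to that of $F$. This proves the claim.

We prove (a) by induction on $\mu(F)$. If $F$ is essential, it agrees by hypothesis. Otherwise $\sigma_m(F)<0$ for some $m$. Let $\eta$ be a root of unity of order $m$. The variety $X^\eta$ has the same fixed locus and the same function $\mu$ as $X$, and $\theta$ is an isomorphism of the classical data of $X^\eta$ and $X'^\eta$. The normal weights of $F$ in $X^\eta$ add up to $\sigma_m(F)$. The claim, applied to $X^\eta$, shows that $F$ agrees.

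Part (b) now follows from Corollary \ref{all}, and part (c) from Proposition \ref{wall}.
\end{proof}

\begin{remark}
The proof gives a recursive procedure. The chain terms are read off from the polar parts in (\ref{relation}), and the vertex terms of type $(0,0)$ come from Lemma \ref{base}. For each higher type, the vanishing of the negative powers of $\lambda$ in the graph sum of the cut is a system of linear equations for the unknown vertex terms. Its coefficients and constant terms are known from the earlier steps. By Lemma \ref{rigid} the system has exactly one solution.
\end{remark}

The conditions with $m>1$ can leave very few essential components.

\begin{corollary}
Let a torus of any rank act on a connected smooth projective variety $X$. Suppose that no two normal weights at a fixed point are negative multiples of each other. Let $F$ be the fixed component over any vertex of the moment polytope. Then the invariants of $X$ and of all its fixed components are determined by those of $F$ and the classical data of a suitable one-parameter subgroup.
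\end{corollary}

\begin{proof}
The one-parameter subgroups which have the same fixed locus and have $F$ as their source contain all lattice points of a nonempty open cone. The ratio of two non-proportional weights is a nonconstant function on this cone. So we can choose the subgroup in such a way that none of these finitely many ratios is an integer. Any component other than $F$ has a negative weight $w$, and now $w$ divides none of its positive weights. Thus $\sigma_{|w|}<0$ there, and $F$ is the only essential component.
\end{proof}

\subsection{Components which cannot be omitted}

\begin{theorem}\label{sharp}
a) Let $r_+\geq r_-\geq0$. There is a variety $X$ with all normal weights $\pm1$, and an automorphism of its classical data, such that $X$ does not agree although all essential components but one do. The exceptional component has $\rk N_1=r_+$ and $\rk N_{-1}=r_-$.

b) Let $A\subset\ZZ$. Theorem \ref{main}(b) holds with the components satisfying $\sigma(F)\in A$ in place of the essential ones if and only if $A\supset\ZZ_{\geq0}$ or $A\supset\ZZ_{\leq0}$.
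\end{theorem}

\begin{proof}
Let $Z$ be a smooth cubic surface with hyperplane class $H$, and let $P=H^\perp\subset H^2(Z)$. Let $\tau$ be the ring automorphism of $H^*(Z)$ which is $-1$ on $P$ and fixes $1$, $H$ and $H^2$. It preserves integration and the Chern classes. It sends the class $\ell$ of a line, whose genus zero invariant is $1$, to the class $\frac23H-\ell$, which contains no curve. Thus $\tau$ does not preserve the invariants of $Z$, nor those of any product $Z\times\PP^j$.

For $r\geq1$, write $Z=D_1\cap\dots\cap D_r\subset\PP^{r+2}$, where $D_1$ is a smooth cubic, the other $D_i$ are hyperplanes, and all intersections are transverse. Let $V_r$ be the fibre product over $\PP^{r+2}$ of the blow-ups of $\PP^{r+2}\times\PP^1$ along $D_i\times\{0\}$, with the diagonal action of $T$. (For $r=1$ this is the kind of master space used in \cite{FL}.) Each factor is a conic bundle with local equation $x_iy_i=f_i$, where $f_i$ defines $D_i$, so $V_r$ is smooth.

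The fixed components of $V_r$ are copies of $\PP^{r+2}$ and of the partial intersections of the $D_i$. Their normal bundles are sums of powers of $\cO(1)$, with weights $\pm1$. The surface $Z$ occurs once, with $\rk N_1=\rk N_{-1}=r$. Let $\theta$ act as $\tau$ on $H^*(Z)$ and as the identity on the other components.

We check that $\theta$ preserves $H^*_T(V_r)$. The closure of $\{x;\ x_0\in Z\}$ is a $(\PP^1)^r$-bundle over $Z$. Pull back $\gamma\in P$ to it and push forward to $V_r$. Since $\gamma H=0$, the result restricts to $\pm\lambda^r\gamma$ on $Z$. On another component $F$ it restricts to a multiple of the push-forward of $\gamma$ under $Z\subset F$. This is zero, because $\dim F\geq3$ and so $H^2(F)=\QQ H$ by the Lefschetz theorem. Hence $\lambda^rP[\lambda]\subset H^*_T(V_r)$.

Now let $\alpha\in H^*_T(V_r)$, and let $\alpha_P$ be the component of $\alpha|_Z$ in $P[\lambda]$. For each $\gamma\in P$, the pairing $(\alpha,\lambda^r\gamma)=\pm\lambda^{-r}\int_Z\alpha_P\gamma$ is a polynomial. So $\alpha_P\in\lambda^rP[\lambda]$, and $\theta\alpha=\alpha-2\alpha_P$ lies in $H^*_T(V_r)$. For degree reasons $\omega_P=0$. Thus $\theta$ is an automorphism of the classical data, and $Z$ is the only component which does not agree. The same is true of $V_0=Z$, with the trivial action and $\omega=H$.

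a) Take $X=V_{r_-}\times\PP^{r_+-r_-}$, with weights $(0,1,\dots,1)$ on the second factor and the automorphism $\theta\otimes1$. One component which does not agree is $Z\times\mathrm{pt}$, and it has the required ranks. If $r_+>r_-$ there is one more, namely $Z\times\PP^{r_+-r_--1}$, and it has $\sigma=-1$. By Corollary \ref{all}, $X$ does not agree.

b) The condition is sufficient by Theorem \ref{main}, applied to the action or to its inverse. If $0\notin A$, then $V_1$ is a counterexample, by Corollary \ref{all}. If $A$ misses both $r>0$ and $-s<0$, take $X=Z\times\PP(\CC^s\oplus\CC^r)$, with weights $0$ and $1$ on the two summands and the automorphism $\tau\otimes1$. Its two fixed components have $\sigma=r$ and $\sigma=-s$. The hypothesis is then empty, while $X$ does not agree.
\end{proof}

\end{document}
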